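\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F^2}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\dbar}{\overline\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}

\title{A Riemann--Roch theorem for zero sets of the Bargmann--Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe geometrically the closed span of an arbitrary system of coherent
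states. Give each point of a planar multiset a cell of area $\pi$, and let
overlapping cells displace one another like an incompressible fluid. We prove
that the dimension of the space of Bargmann--Fock functions vanishing on the
multiset equals the uncovered area divided by $\pi$, with an error of at most
one. The error is sharp, and a single integral determines the exact value. The
formula also holds locally, with an error bounded by an absolute constant times
the perimeter of the region. No separation, density or regularity is assumed.
We deduce the completeness threshold for every ergodic point process, including
the critical case, and an Aharonov--Casher theorem for arbitrary bounded
magnetic fields. We also show that every incomplete system of coherent states
is part of a complete and minimal one.
\end{abstract}

\medskip
\noindent\textbf{Keywords.}
Bargmann--Fock space; zero set; uniqueness set; coherent states; partial
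balayage; reproducing kernel; zero modes.
\smallskip

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 30H20; Secondary 31A05, 42C30, 60G55.

\section{Introduction}

Let $\F$ be the Hilbert space of entire functions with finite norm
\[
 \|f\|_2^2=\frac1\pi\int_\C|f(z)|^2e^{-|z|^2}\,dA(z).
\]
For a locally finite multiset $\Lambda\subset\C$, let $\I(\Lambda)$ be the
subspace of functions that vanish on $\Lambda$ to at least the given orders.
It is the orthogonal complement of the coherent states
$e^{\overline\lambda z-|\lambda|^2/2}$, $\lambda\in\Lambda$, with derivative
kernels included at multiple points. These states are complete precisely when
$\I(\Lambda)=\{0\}$, and $\Lambda$ is then a \emph{uniqueness multiset}. All
other multisets are contained in an \emph{exact zero multiset}, that is, in the
full divisor of a nonzero function in $\F$.

A principle going back to von Neumann says that each coherent state accounts
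for one cell of phase space. In our normalization a cell has area $\pi$. The
principle is correct for lattices \cite{BBGK,Perelomov}, and it underlies the
density theorems for sampling and interpolation \cite{Lyubarskii,Seip,SW}. For
general configurations, counting points gives the wrong answer. A complete and
minimal system can have lower density zero, and its upper density can be
smaller or larger than the critical one \cite{ALS,BBK}. Hou and Ma \cite{HouMa}
showed that the radial counting function and finitely many angular moments on
every circle do not decide completeness. We prove that the principle holds for
every configuration, provided that the cells are allowed to change shape.

\medskip\noindent\textbf{The cell sum.}
Put a unit disk at each point of a finite multiset $\Lambda$. Where disks
overlap, let the excess spread out evenly until nothing is covered twice. The
result is a bounded open set $\Omega(\Lambda)$ of area $\pi\,\#\Lambda$. Up to a
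null set, it is determined by the mean value property
\[
 \sum_{\lambda\in\Lambda}h(\lambda)\le\frac1\pi\int_{\Omega(\Lambda)}h\,dA
 \qquad\text{for all integrable subharmonic $h$ on }\Omega(\Lambda).
\]
This set is known as a quadrature domain, a Hele-Shaw domain, or a smash sum
\cite{Sakai,GS,LP}. We call it the \emph{cell sum}. Its \emph{depth function}
\begin{equation}\label{eq:depth}
 w_\Lambda(z)=\frac1\pi\int_{\Omega(\Lambda)}\log|z-\zeta|\,dA(\zeta)
              -\sum_{\lambda\in\Lambda}\log|z-\lambda|
\end{equation}
is positive on $\Omega(\Lambda)$ and zero elsewhere. Both objects increase with
$\Lambda$. For infinite $\Lambda$ we define them as the increasing limits over
finite parts, and we call
\[
 V(\Lambda)=\C\setminus\Omega(\Lambda)
\]
the \emph{vacant set}. Section~\ref{sec:cells} contains the construction. We
write $|E|$ for the area of $E$.

\medskip\noindent\textbf{Theorem A (Dimension formula and completeness criterion).}
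For every locally finite multiset $\Lambda$, with $V=V(\Lambda)$,
\[
 \frac{|V|}{\pi}-1\ \le\ \dim\I(\Lambda)\ \le\ \frac{|V|}{\pi}+1,
\]
where infinite values are allowed. Moreover, $\Lambda$ is a uniqueness multiset
if and only if either $V=\varnothing$, or $|V|\le\pi$ and
\[
 \int_\C e^{-2w_\Lambda-2U}\,dA=\infty,\qquad\text{where}\quad
 U(z)=\frac1\pi\int_V\log\frac{|z-\zeta|}{1+|\zeta|}\,dA(\zeta).
\]
If $|V|<\infty$, then $\Lambda$ is either a uniqueness multiset or an exact zero
multiset.

\medskip
Theorem~\ref{thm:global} gives the exact dimension in all cases. Both bounds
are attained, and the integral test cannot be omitted
(Section~\ref{sec:examples}). The statement resembles the Riemann--Roch
theorem: the plane supplies one function per area $\pi$, and each zero uses up
one cell.

The vacant set also tells where the functions of $\I(\Lambda)$ live. Put
\[
 \rho_\Lambda(z)=\sup\bigl\{|f(z)|^2e^{-|z|^2}:f\in\I(\Lambda),\ \|f\|_2\le1\bigr\}.
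\]
This is the squared distance from the coherent state at $z$ to the span of
those on $\Lambda$. Since $\pi^{-1}\int_\C\rho_\Lambda\,dA=\dim\I(\Lambda)$, it
measures the local dimension of $\I(\Lambda)$.

\medskip\noindent\textbf{Theorem B (Local dimension formula).}
There are absolute constants $c,C>0$ such that the following statements hold
for every locally finite multiset $\Lambda$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item We have $\rho_\Lambda\le e^{-2w_\Lambda}$. If the disk $D(z,r)$ contains
vacant area at least $3\pi$, then
$\rho_\Lambda(z)\ge c\,r^{-12}e^{-2w_\Lambda(z)}$.
\item For every bounded set $E$ of finite perimeter,
\[
 \left|\int_E\rho_\Lambda\,dA-|E\cap V(\Lambda)|\right|\le C\,\Per(E).
\]
\end{enumerate}

The proof is in Section~\ref{sec:local}. The constants do not depend on the
multiplicities, the clustering or the gaps of $\Lambda$. The order of the error
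in (ii) is optimal.

\medskip\noindent\textbf{Theorem C (Random configurations).}
Let $\Lambda$ be a stationary ergodic point process of finite intensity
$\delta/\pi$. If $\delta\ge1$, the coherent states on $\Lambda$ are almost
surely complete. If $\delta<1$, their span almost surely has infinite
codimension. In both cases $\mathbb E\rho_\Lambda(0)=(1-\delta)_+$.

\medskip\noindent\textbf{Theorem D (Completion).}
Every multiset that is not a uniqueness multiset lies in an exact zero multiset
that is maximal under inclusion. Every incomplete system of distinct coherent
states is part of a complete and minimal system.

\medskip
These results are proved in Sections~\ref{sec:random} and~\ref{sec:maximal},
respectively.

\medskip\noindent\textbf{Other weights and scope.}
We prove Theorems A and B for all weights $e^{-2\psi}$ with $\Delta\psi\le2$.
No lower bound on $\Delta\psi$ is needed. This covers weighted Fock spaces with
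bounded Laplacian. It also counts the zero modes of the planar Pauli operator
for every bounded magnetic field, even one that changes sign and has no total
flux (Corollary~\ref{cor:pauli}). In the unit disk, hyperbolic cell sums
characterize the exact zero sets of the growth spaces $A^{-\alpha}$
(Theorem~\ref{thm:disk}).

When $|V(\Lambda)|=\infty$, our results place $\Lambda$ inside exact zero
multisets, but they do not decide whether $\Lambda$ is itself exact. That
property is not monotone in $\Lambda$, and \cite{HouMa} gives a variational
criterion for it.

\medskip\noindent\textbf{Relation to earlier work.}
The closest results are the entropy criterion of Hou and Ma \cite{HouMa} for
exact zero multisets and the criterion of Hou and Yang \cite{HouYang} for
uniqueness. The latter is a divergence condition on a functional of Jensen
potentials. Its proof passes from subharmonic to holomorphic functions without
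changing the weight. Dual criteria of this type were developed by Khabibullin
\cite{Khabibullin}, and envelopes are central to Koosis's treatment of the
Beurling--Malliavin theorem \cite{Koosis}. Thus a necessary and sufficient
condition for uniqueness was already known in dual form. What we add is its
geometric form, the dimension formula and the local formula.

Zhu \cite{Zhu} determined the structure of $\I(\Lambda)$ when its dimension is
known to be finite. Borichev, Hartmann, Kellay and Massaneda \cite{BHKM} derived
uniqueness from a covering by round disks whose areas match the
multiplicities. Cell sums appear as screening regions in the work of Lieb,
Rougerie and Yngvason on Laughlin states \cite{LRY}. When a fixed weight is
multiplied by a large parameter, Bergman densities converge to the Laplacian of
the subharmonic envelope \cite{Berman,HM}. Theorem B is a version of this with
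no large parameter and with constants independent of the weight.

For subharmonic weights, the dimension was found by Aharonov and Casher
\cite{AC} and by Rozenblum and Shirokov \cite{RS}; see also \cite{BLY}. As in
that line of work, we gain decay by splitting off a finite part of a Riesz
measure. Lemma~\ref{lem:ward} is the Ward equation of Ameur, Kang and Makarov
\cite{AKM}, which we prove for our spaces. The radius in
Lemma~\ref{lem:gradient} follows Christ \cite{Christ}.

Earlier results on random completeness treat particular models: perturbed
lattices \cite{CLP}, the Ginibre process \cite{Ghosh}, and zeros of Gaussian
functions \cite{LZ}. Belov \cite{Belov} proved the analogue of Theorem D for
exponentials and for de Branges spaces. Our proof is different. Its use of
Jensen means is in the spirit of \cite{LZ}.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:cells} constructs cell sums. Sections~\ref{sec:global}
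and~\ref{sec:local} prove the global and local formulas.
Section~\ref{sec:maximal} treats maximal zero sets and sharpness, and
Section~\ref{sec:random} treats random configurations and zero modes.
Section~\ref{sec:disk} concerns the unit disk.

\section{Cell sums and subharmonic envelopes}\label{sec:cells}

\subsection{Preliminaries}

We use standard facts of potential theory from \cite{Ransford}. Subharmonic
functions are not identically $-\infty$, and the Riesz measure of $u$ is
$\frac1{2\pi}\Delta u$. Multisets are regarded as counting measures. The mean of
$u$ over the circle of center $z$ and radius $t$ is denoted by $S_tu(z)$. The
letters $c,C$ stand for positive absolute constants. If $\tau$ is a measure with
$0\le\tau\le dA/\pi$, then
\begin{equation}\label{eq:logbound}
 \int\log^+\frac1{|z-\zeta|}\,d\tau(\zeta)\le\frac12,\qquad z\in\C.
\end{equation}

A \emph{weight} is a function $\psi:\C\to(-\infty,\infty]$ such that
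$|z|^2/2-\psi$ is subharmonic. Translates of weights are weights. A weight is
lower semicontinuous and locally integrable, and it satisfies
\begin{equation}\label{eq:super}
 S_t\psi\le\psi+t^2/2.
\end{equation}
Let $H_\psi$ be the space of entire functions $g$ with
\[
 \|g\|^2=\frac1\pi\int_\C|g|^2e^{-2\psi}\,dA<\infty.
\]
Given $\Lambda$, choose an entire function $P$ with divisor $\Lambda$ and put
$\psi_\Lambda=|z|^2/2-\log|P|$. This is a weight, and $g\mapsto gP$ maps
$H_{\psi_\Lambda}$ isometrically onto $\I(\Lambda)$.

\subsection{The envelope}

Let $v$ be the supremum of all subharmonic minorants of $\psi$, and set
\[
 w=\psi-v,\qquad V=\{w=0\},\qquad \mu=\frac1{2\pi}\Delta v,\qquad m=\mu(\C).
\]
If there is no minorant, we put $w=\infty$, $V=\varnothing$ and $\mu=0$. The
next lemma is standard in the theory of the obstacle problem. We include a proof
because $\psi$ may be singular.

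\begin{lemma}[Regularity of the envelope]\label{lem:envelope}
Suppose that $\psi$ has a subharmonic minorant. Then $v$ is a subharmonic
minorant of class $C^1$, and $\mu=s\,dA/\pi$ with $0\le s\le1$. The set $V$ is
closed, and $v$ is harmonic off $V$. On an open set where $\Delta\psi$ is a
bounded function, $\Delta v=\one_V\Delta\psi$ almost everywhere.
\end{lemma}

\begin{proof}
Every minorant is bounded by the mean of $\psi$ over $D(z,1)$, which is
continuous in $z$. Hence the upper regularization $v^*$ is subharmonic and
equals $v$ almost everywhere. The subharmonic function $v^*+|z|^2/2-\psi$ is at
most $|z|^2/2$ almost everywhere, and therefore everywhere. So $v^*\le\psi$ and
$v=v^*$.

By \eqref{eq:super}, $S_tv-t^2/2$ is another subharmonic minorant. Thus
$0\le S_tv-v\le t^2/2$. Since $4t^{-2}(S_tv-v)\to\Delta v$ in distributions as
$t\to0$, we obtain $0\le\Delta v\le2$. It follows that $v\in W^{2,p}_{\rm loc}$
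for all $p<\infty$, and in particular $v\in C^1$.

Now $w$ is lower semicontinuous, so $V$ is closed. A point outside $V$ is the
center of a disk on which $\sup v<\inf\psi$. The Poisson modification of $v$ in
this disk is still a minorant, so $v$ is harmonic there. Finally, where
$\Delta\psi$ is bounded we have $w\in W^{2,2}_{\rm loc}$, and the second
derivatives of $w$ vanish almost everywhere on $\{w=0\}$.
\end{proof}

\subsection{Construction of the cell sum}

For any locally finite multiset define
\begin{equation}\label{eq:obstacle}
 w_\Lambda(z)=\frac{|z|^2}2-\sup\Bigl\{T(z):T\text{ subharmonic},\
 T\le\frac{|\cdot|^2}2,\ \frac1{2\pi}\Delta T\ge\Lambda\Bigr\},
\end{equation}
with $\sup\varnothing=-\infty$, and put $\Omega(\Lambda)=\{w_\Lambda>0\}$. The
competitors $T$ are exactly the sums of $\log|P|$ and a subharmonic minorant of
$\psi_\Lambda$. So for $\psi=\psi_\Lambda$ we have $w=w_\Lambda$ and
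$V=V(\Lambda)$. Since $w_\Lambda=\infty$ on $\Lambda$, Lemma~\ref{lem:envelope}
gives
\begin{equation}\label{eq:vacant}
 s=\one_{V(\Lambda)},\qquad m=\frac{|V(\Lambda)|}\pi,\qquad
 \Delta w_\Lambda=2\cdot\one_{\Omega(\Lambda)}-2\pi\Lambda.
\end{equation}
The last identity assumes that $w_\Lambda\not\equiv\infty$.

\begin{proposition}\label{prop:cells}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $\Lambda_n$ increases to $\Lambda$, then $w_{\Lambda_n}$ increases to
$w_\Lambda$, and $\Omega(\Lambda)=\bigcup_n\Omega(\Lambda_n)$.
\item If $\Lambda$ is finite, then $\Omega(\Lambda)$ is bounded, its area is
$\pi\,\#\Lambda$, and \eqref{eq:depth} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Monotonicity is clear from \eqref{eq:obstacle}. The functions
$T_n=|z|^2/2-w_{\Lambda_n}$ decrease to a limit $T\ge|z|^2/2-w_\Lambda$. If
$T\equiv-\infty$, equality holds. Otherwise $T$ is subharmonic and $T_n\to T$ in
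$L^1_{\rm loc}$. Its Riesz measure then dominates every $\Lambda_n$, so $T$ is a
competitor for $\Lambda$, and again equality holds.

(ii) Let $N=\#\Lambda\ge1$. With $x=|z|^2/N$, put
$W_0(z)=\frac N2(x-1-\log x)$ for $x<1$, and $W_0(z)=0$ otherwise. Then
$W_0\ge0$ and $\Delta W_0=2\cdot\one_{D(0,\sqrt N)}-2\pi N\delta_0$. For
$W=N^{-1}\sum_\lambda W_0(\cdot-\lambda)$, the function $|z|^2/2-W$ is a
competitor in \eqref{eq:obstacle}. Hence $w_\Lambda\le W$ has compact support.
It is therefore the logarithmic potential of its Laplacian, and this Laplacian
has total mass zero. Both assertions now follow from \eqref{eq:vacant}.
\end{proof}

In particular, the cell of a point of multiplicity $N$ is the disk of radius
$\sqrt N$ around it. For the equivalence with the mean value property in the
introduction, which we shall not use, see \cite{Sakai,GS}.

\section{The dimension formula}\label{sec:global}

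\begin{theorem}[Dimension for an arbitrary weight]\label{thm:global}
For every weight $\psi$ we have $m-1\le\dim H_\psi\le m+1$. More precisely:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $V=\varnothing$, then $H_\psi=\{0\}$.
\item If $m=\infty$, then $\dim H_\psi=\infty$.
\item Suppose that $\psi$ has a subharmonic minorant and $m<\infty$. Put
\[
 U(z)=\int\log\frac{|z-\zeta|}{1+|\zeta|}\,d\mu(\zeta),\qquad
 d=\#\Bigl\{j\ge0:\int_\C|z|^{2j}e^{-2w-2U}dA<\infty\Bigr\}.
\]
There is an entire function $g_0$ with $|g_0|=e^{v-U}$, and $H_\psi$ consists of
the products $pg_0$ with $p$ a polynomial of degree less than $d$. Moreover,
$\lceil m\rceil-1\le d\le\lfloor m\rfloor+1$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Pointwise bounds and division]\label{lem:means}
If $0\ne g\in H_\psi$, then $\psi$ has a subharmonic minorant and
\begin{equation}\label{eq:pointwise}
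 |g|\le\|g\|e^{v}\le\|g\|e^\psi.
\end{equation}
Also, $|g|e^{-\psi}\to0$ at infinity. For every entire $q$ and every $z\in\C$,
\begin{equation}\label{eq:division}
 \|q\|\le\|(\cdot-z)q\|.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and an entire $q\ne0$, and put $F=|q|^2e^{-2\psi}$. The function
$F(\zeta)e^{|\zeta-z|^2}$ is the exponential of a subharmonic function. Its mean
$M(t)$ over the circle $|\zeta-z|^2=t$ is therefore nondecreasing and at least
$F(z)$. In polar coordinates,
\[
 \|q\|^2=\int_0^\infty M(t)e^{-t}dt,\qquad
 \|(\cdot-z)q\|^2=\int_0^\infty tM(t)e^{-t}dt.
\]
If the second integral is finite, so is the first, and their difference is
\[
 \int_0^\infty(t-1)\bigl(M(t)-M(1)\bigr)e^{-t}dt\ge0.
\]
This proves \eqref{eq:division}.

Now take $q=g$. The first formula gives $F(z)\le\|g\|^2$. Thus
$\log(|g|/\|g\|)$ is a subharmonic minorant of $\psi$, which proves
\eqref{eq:pointwise}. Restricting the integral to $t<1$ gives
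$F(z)\le C\int_{D(z,1)}F\,dA$, and this tends to zero at infinity.
\end{proof}

By the lemma, $H_\psi$ is a reproducing kernel Hilbert space in which zeros can
be divided out. If $H_\psi\ne\{0\}$, its elements therefore have no common zero.

\begin{lemma}[Functions from vacant area]\label{lem:construction}
Let $N\ge0$ be an integer, and suppose that $\mu(D(0,r))\ge N+3$. There is an
entire function $g$ such that
\[
 |g(0)|\ge c\,r^{-N-3}e^{v(0)},\qquad
 \int_\C(1+|z|^2)^N|g|^2e^{-2\psi}\,dA\le C_N\,r^{2N+6},
\]
where $C_N$ depends only on $N$.
\end{lemma}

\begin{proof}
Since $\mu\le dA/\pi$, we have $r\ge\sqrt3$. Choose a measure $\tau\le\mu$ of
mass $N+3$ carried by $D(0,r)$, and put $L(z)=\int\log|z-\zeta|\,d\tau(\zeta)$.
By \eqref{eq:logbound}, $L\ge-1/2$. For $|z|\ge2r$ we have
$L(z)\ge(N+3)\log(|z|/2)$. Consequently
\begin{equation}\label{eq:L}
 e^{-2L(z)}\le C_N\,r^{2N+6}(1+|z|^2)^{-N-3},\qquad e^{L(0)}\le r^{N+3}.
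\end{equation}

The function $v_0=v-L$ is subharmonic, with $\Delta v_0\le2$. Subtracting the
potential of its Riesz measure on $D(0,2)$, we find a holomorphic function $a$
on that disk with $|v_0-\operatorname{Re}a|\le C$. Fix a smooth cutoff $\chi$
that is supported in $D(0,2)$ and equals one on $D(0,1)$.

We use H\"ormander's theorem \cite[Theorem~4.4.2]{Hormander} in the following
form. If $\varphi$ is subharmonic on $\C$ and
$\int|\beta|^2e^{-\varphi}dA<\infty$, then $\dbar y=\beta$ has a solution with
\[
 \int|y|^2e^{-\varphi}(1+|z|^2)^{-2}dA\le\int|\beta|^2e^{-\varphi}dA.
\]
Apply it with $\varphi=2v_0+\log|z|^2$ and $\beta=e^a\dbar\chi$. The right side
is at most $C$. The solution $y$ is holomorphic in $D(0,1)$, and the singularity
of $\varphi$ forces $y(0)=0$. Hence $g=\chi e^a-y$ is entire and
\[
 |g(0)|\ge c\,e^{v_0(0)},\qquad
 \int|g|^2e^{-2v_0}(1+|z|^2)^{-3}dA\le C.
\]
Since $e^{-2\psi}\le e^{-2v_0}e^{-2L}$, the claim follows from \eqref{eq:L}.
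\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
(i) Let $0\ne g\in H_\psi$. The function $|g|e^{-\psi}$ is upper semicontinuous
and tends to zero at infinity. It therefore attains a positive maximum $M$ at
some point $z_0$. The minorant $\log(|g|/M)$ touches $\psi$ at $z_0$, so
$z_0\in V$.

(ii) For each $N$, Lemma~\ref{lem:construction} gives $g\ne0$ with
$g,zg,\dots,z^Ng\in H_\psi$.

(iii) We first estimate $U$. The elementary inequalities
\[
 \frac{\min(1,|z-\zeta|)}{2+|z|}\le\frac{|z-\zeta|}{1+|\zeta|}\le1+|z|
\]
show that $U$ is finite and that $U(z)\le m\log(1+|z|)$. Given $\varepsilon>0$,
split $\mu$ into a compactly supported part and a remainder of mass less than
$\varepsilon$. The first part contributes at least
$(m-\varepsilon)\log|z|-O(1)$ as $z\to\infty$. By the left inequality and
\eqref{eq:logbound}, the remainder contributes at least
$-\varepsilon\log(2+|z|)-1/2$. Thus
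\begin{equation}\label{eq:U}
 U(z)=(m+o(1))\log|z|\qquad(z\to\infty).
\end{equation}

The function $v-U$ is harmonic, so it equals $\log|g_0|$ for an entire
$g_0$ without zeros. If $g\in H_\psi$, then \eqref{eq:pointwise} gives
$|g/g_0|\le\|g\|(1+|z|)^m$. Hence $g=pg_0$, where $p$ is a polynomial of degree
at most $m$. Conversely, for any polynomial $p$,
\[
 \|pg_0\|^2=\frac1\pi\int|p|^2e^{-2w-2U}dA.
\]
The factor $e^{-2w-2U}$ is locally bounded, so finiteness depends only on the
degree of $p$. This proves the description of $H_\psi$ and the bound
$d\le\lfloor m\rfloor+1$. Since $w\ge0$, \eqref{eq:U} makes the integral finite
for every degree less than $m-1$. Hence $d\ge\lceil m\rceil-1$.

If $\psi$ has no minorant, then $m=0$ and $H_\psi=\{0\}$. So the bounds
$m-1\le\dim H_\psi\le m+1$ hold in every case.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem~\ref{thm:global} to $\psi_\Lambda$, using \eqref{eq:vacant}. If
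$|V|>\pi$, the dimension is positive. If $V\ne\varnothing$ and $|V|\le\pi$, then
$d=0$ exactly when the integral with $j=0$ diverges. Finally, if $|V|<\infty$
and $\I(\Lambda)\ne\{0\}$, then $g_0P$ lies in $\F$ and has divisor $\Lambda$.
\end{proof}

For the properties that are unaffected by finite modifications, no integral is
needed.

\begin{corollary}[Infinite deficiency and infinite excess]
The space $\I(\Lambda)$ is infinite dimensional if and only if
$|V(\Lambda)|=\infty$. The multiset $\Lambda$ remains a uniqueness multiset
after every finite deletion if and only if $\Omega(\Lambda-F)=\C$ for every
finite $F\le\Lambda$.
\end{corollary}

\begin{proof}
The first assertion and the sufficiency in the second are contained in
Theorem A. For the necessity we may assume that $\Lambda$ is infinite. Suppose
that $V(\Lambda-F)\ne\varnothing$, and let $v$ be the corresponding envelope.
After two further points $a,b$ are deleted, the new weight has the minorant
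$v+\log|z-a|+\log|z-b|$. By Jensen's formula, a larger subharmonic function on
$\C$ has at least as much Riesz mass. So the new envelope has $m\ge2$, and the
dimension is at least one.
\end{proof}

\section{Reproducing kernels and the local formula}\label{sec:local}

Let $k_z$ be the reproducing kernel of $H_\psi$ at $z$, and put
\[
 K(z)=k_z(z),\qquad\rho=Ke^{-2\psi}.
\]
For $\psi=\psi_\Lambda$ we have $\rho=\rho_\Lambda$. Recall that
$\mu=s\,dA/\pi$.

\begin{theorem}[Local formula for an arbitrary weight]\label{thm:local}
Let $\psi$ be a weight.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item We have $K\le e^{2v}$. If $\mu(D(z,r))\ge3$, then
$K(z)\ge c\,r^{-12}e^{2v(z)}$.
\item For every real $\varphi\in C_c^\infty(\C)$,
\[
 \left|\int\varphi\,(\rho-s)\,dA\right|\le C\int|\nabla\varphi|\,dA.
\]
\end{enumerate}
\end{theorem}

Part (i) follows from \eqref{eq:pointwise} and from
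Lemma~\ref{lem:construction} with $N=0$, applied to a translate of $\psi$. For
part (ii) we compare both $\rho$ and $s$ with the curvature
\[
 \kappa=\tfrac14\Delta\log K.
\]
If $H_\psi\ne\{0\}$, then $K$ is positive and smooth, so $\kappa$ is well
defined.

\subsection{Density and curvature}

\begin{lemma}[Ward equation]\label{lem:ward}
If $H_\psi\ne\{0\}$, then $0\le\kappa\le1$, and for real
$\varphi\in C_c^\infty(\C)$,
\[
 \left|\int\varphi\,(\rho-\kappa)\,dA\right|\le\int|\nabla\varphi|\,dA.
\]
\end{lemma}

\begin{proof}
The map $z\mapsto k_z\in H_\psi$ is antiholomorphic. Its derivative
$\ell_z=\dbar_zk_z$ satisfies $\langle g,\ell_z\rangle=g'(z)$. We also have
$\dbar K(z)=\ell_z(z)$ and $\partial\dbar K(z)=\|\ell_z\|^2$. Let
\[
 g_z=\ell_z-\frac{\ell_z(z)}{K(z)}\,k_z
\]
be the projection of $\ell_z$ onto the functions vanishing at $z$. Then
\[
 g_z'(z)=\langle g_z,\ell_z\rangle=\|g_z\|^2=K(z)\kappa(z).
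\]
Put $q_z(\zeta)=g_z(\zeta)/(\zeta-z)$. By \eqref{eq:division}, $q_z\in H_\psi$
and $\|q_z\|\le\|g_z\|$. Therefore
\[
 (K\kappa)^2=|q_z(z)|^2\le K\|q_z\|^2\le K^2\kappa,
\]
which gives $0\le\kappa\le1$.

Consider the Berezin kernel and its derivative,
\[
 B(z,\zeta)=\frac{|k_z(\zeta)|^2}{K(z)}e^{-2\psi(\zeta)},\qquad
 \dbar_zB(z,\zeta)=\frac{g_z(\zeta)\overline{k_z(\zeta)}}{K(z)}e^{-2\psi(\zeta)}.
\]
Fix $z$, and let $b(\zeta)$ be the modulus of either one. By
\eqref{eq:pointwise}, the Cauchy--Schwarz inequality and $\kappa\le1$, we have
$b\le1$ and $\pi^{-1}\int b\,dA\le1$. Among such functions, the indicator of
$D(z,1)$ maximizes the integral against $|z-\zeta|^{-1}$. Hence
\begin{equation}\label{eq:cauchy}
 \frac1\pi\int\frac{b(\zeta)}{|z-\zeta|}\,dA(\zeta)\le2.
\end{equation}
In particular, $X(z)=\pi^{-1}\int B(z,\zeta)(z-\zeta)^{-1}dA(\zeta)$ satisfies
$|X|\le2$. The reproducing property gives
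\[
 \frac1\pi\int\frac{\dbar_zB(z,\zeta)}{z-\zeta}\,dA(\zeta)
 =-\frac{\langle q_z,k_z\rangle}{K(z)}=-\kappa(z).
\]
For fixed $\zeta$, the Cauchy--Pompeiu formula gives
\[
 \frac1\pi\int\frac{\dbar_z\bigl(\varphi(z)B(z,\zeta)\bigr)}{z-\zeta}\,dA(z)
 =-\varphi(\zeta)B(\zeta,\zeta)=-\varphi(\zeta)\rho(\zeta).
\]
Integrate this identity in $\zeta$. Fubini's theorem applies by
\eqref{eq:cauchy}, and we obtain
\[
 \int\varphi\,(\rho-\kappa)\,dA=-\int X\,\dbar\varphi\,dA.
\]
Since $|\dbar\varphi|=|\nabla\varphi|/2$, the lemma follows.
\end{proof}

\subsection{Curvature and vacant area}

The function $h=\log K-2v$ satisfies $\Delta h=4(\kappa-s)$. It need not be
bounded, as Example~\ref{ex:lattice} shows. However, $|h|$ is large only where
vacant area is scarce, and there $h$ is nearly harmonic.

\begin{lemma}[Uniform gradient bound]\label{lem:gradient}
If $m>3$, then $|\nabla h|\le C$ on $\C$.
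\end{lemma}

\begin{proof}
Fix $z$, and choose $r$ with $\mu(D(z,r))=3$. Then $r\ge\sqrt3$. If
$|\zeta-z|\le r$, then $\mu(D(\zeta,2r))\ge3$. By Theorem~\ref{thm:local}(i),
\begin{equation}\label{eq:h}
 -C\log r\le h(\zeta)\le0\qquad(|\zeta-z|\le r).
\end{equation}
Jensen's formula for $h$ reads
\[
 \frac2\pi\int_{D(z,r)}\log\frac r{|\zeta-z|}\,\kappa(\zeta)\,dA(\zeta)
 =S_rh(z)-h(z)+2\int_{D(z,r)}\log\frac r{|\zeta-z|}\,d\mu(\zeta).
\]
By \eqref{eq:logbound}, the last integral is at most $3\log r+1/2$. With
\eqref{eq:h}, this bounds the right side by $C\log r$.

Put $t=\sqrt r$. On $D(z,t)$ the logarithm on the left is at least
$\frac12\log r$. Since $\kappa\ge0$, we obtain
$\int_{D(z,t)}\kappa\,dA\le C$. Therefore
\[
 \int_{D(z,t)}|\Delta h|\,dA\le C,\qquad|\Delta h|\le4,
\]
where the second bound uses $0\le\kappa\le1$ and $0\le s\le1$. Differentiating
the Poisson--Green representation of $h$ on $D(z,t)$ at the center gives
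\[
 |\nabla h(z)|\le\frac2t\max_{|\zeta-z|=t}|h(\zeta)|
 +\frac1{2\pi}\int_{D(z,t)}\frac{|\Delta h(\zeta)|}{|\zeta-z|}\,dA(\zeta).
\]
The first term is at most $C(\log r)/\sqrt r\le C$. In the second, use the
pointwise bound for $|\zeta-z|<1$ and the integral bound elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}\textup{(ii)}]
Suppose that $m>3$. Then $H_\psi\ne\{0\}$, and
\[
 \int\varphi\,(\kappa-s)\,dA=-\frac14\int\nabla\varphi\cdot\nabla h\,dA.
\]
Lemmas~\ref{lem:ward} and~\ref{lem:gradient} give the estimate.

If $m\le3$, then $\dim H_\psi\le4$, so $\int(\rho+s)\,dA\le7\pi$. Both functions
take values in $[0,1]$, and hence $\|\rho-s\|_{L^2}^2\le7\pi$. The estimate now
follows from the Sobolev inequality
$\|\varphi\|_{L^2}\le C\|\nabla\varphi\|_{L^1}$.
\end{proof}

Theorem B is the case $\psi=\psi_\Lambda$. For its second part, let $\varphi$
run through mollifications of $\one_E$, which satisfy
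$\int|\nabla\varphi|\,dA\le\Per(E)$.

\section{Maximal zero sets and sharpness}\label{sec:maximal}

\subsection{Generic functions have maximal zero sets}

\begin{theorem}\label{thm:generic}
Suppose that $\I(\Lambda)\ne\{0\}$. For every $G$ in a dense $G_\delta$ subset
of $\I(\Lambda)$, the divisor $Z$ of $G$ satisfies $\I(Z)=\C G$, and $Z-\Lambda$
is simple and disjoint from $\Lambda$.
\end{theorem}

\begin{proof}
We work in $H=H_{\psi_\Lambda}$ and write $G=gP$. For an entire function
$g\ne0$, put
\[
 \Phi_R(g)=\frac1{2\pi}\int_0^{2\pi}\log|g(Re^{it})|\,dt,\qquad
 M_R=\sup_{\|g\|=1}\Phi_R(g).
\]
The number $M_R$ is finite by \eqref{eq:pointwise}. Jensen's formula and
Hurwitz's theorem show that $\Phi_R$ is continuous on $H\setminus\{0\}$. Hence
\[
 \mathcal O_n=\bigl\{g\in H\setminus\{0\}:
 \Phi_R(g)>M_R-\tfrac12\log R\text{ for some }R>n\bigr\}
\]
is open.

We claim that it is dense. Fix $g_1\in H$ and $\varepsilon>0$. Choose $R>n$ with
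$\frac12\log R>1-\log\varepsilon$, and then a unit vector $g_2$ with
$\Phi_R(g_2)>M_R-1$. The mean of $\log|a+\xi b|$ over $|\xi|=1$ is at least
$\log|b|$. So for some unimodular $\xi$,
\[
 \Phi_R(g_1+\varepsilon\xi g_2)\ge\log\varepsilon+\Phi_R(g_2)>M_R-\tfrac12\log R.
\]
This proves the claim.

Let $g\in\bigcap_n\mathcal O_n$, and suppose that $qg\in H$ with $q\ne0$ entire.
Along a sequence $R\to\infty$,
\[
 \Phi_R(q)=\Phi_R(qg)-\Phi_R(g)\le\log\|qg\|+\tfrac12\log R.
\]
A zero of $q$ would give $\Phi_R(q)\ge\log R-O(1)$, so $q$ has no zeros. Since
$(q-q(0))g\in H$ as well, $q-q(0)$ must vanish identically. Thus $\I(Z)=\C G$.

For each $\lambda\in\Lambda$, the condition $g(\lambda)\ne0$ is open and dense,
because $H$ has no common zeros. The condition that $g$ have no multiple zero in
$\{|z|\le n\}$ is open. To see that it is dense, use \eqref{eq:division} to find
$g_2\in H$ without zeros in this disk. For any $g_1\in H$, the function
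$g_1-ag_2$ has a multiple zero there only if $a$ is one of the finitely many
critical values of $g_1/g_2$ on the disk. Baire's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem D]
Take $G$ and $Z$ from Theorem~\ref{thm:generic}. Since $\I(Z)=\C G$, every
strictly larger multiset is a uniqueness multiset, so $Z$ is maximal. If
$\Lambda$ is simple, so is $Z$. Choose $a\notin Z$. The coherent states on
$Z\cup\{a\}$ are complete. The functions $G$ and $G(z)(z-a)/(z-\lambda)$,
$\lambda\in Z$, lie in $\F$ and form a biorthogonal system after normalization.
So the system is also minimal.
\end{proof}

\subsection{Sharpness}\label{sec:examples}

\begin{example}[The lower bound and the power of $r$]\label{ex:lattice}
Let $\mathcal L=\sqrt\pi(\mathbb Z+i\mathbb Z)$. Its sigma function satisfies
$|\sigma(z)|e^{-|z|^2/2}\asymp\dist(z,\mathcal L)$; see
\cite[Chapter~5]{ZhuBook}. Delete $n\ge0$ lattice points, the zeros of a
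polynomial $Q$, and take $P=\sigma/Q$. Then $\psi\ge n\log^+|z|-O(1)$, and the
means of $\psi$ over unit disks are at most $n\log^+|z|+O(1)$. Hence
$v=n\log^+|z|+O(1)$ and $|V|=n\pi$.

By \eqref{eq:pointwise}, $H_\psi$ consists of polynomials, and the admissible
degrees are those less than $n-1$. For $n\ge1$ the lower bound in Theorem A is
therefore attained. For $n=4$, at the centers of the lattice squares, $w$ is
bounded while $\rho=O(|z|^{-4})$. So some power of $r$ is needed in
Theorem B(i). We have not tried to optimize the exponent $12$.
\end{example}

\begin{example}[The upper bound]
Apply Theorem~\ref{thm:generic} with $\Lambda=\varnothing$. By the
Banach--Steinhaus theorem, we may require in addition that
\[
 \sup_n\,n\,|G(z_n)|e^{-|z_n|^2/2}=\infty,\qquad z_n=e^n.
\]
The divisor $Z$ of $G$ has $\dim\I(Z)=1$, so $m\le2$. By
Theorem~\ref{thm:global}(iii), $|G|e^{-|z|^2/2}$ is a constant multiple of
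$e^{-w-U}$. If $m>0$, then \eqref{eq:U} contradicts the displayed condition.
Hence $|V(Z)|=0$, and the upper bound in Theorem A is attained. The full lattice
also has vacant area zero, and it is a uniqueness set. Thus area alone cannot
replace the integral test.
\end{example}

\begin{example}[The perimeter term]
Let $\Lambda$ be the origin with multiplicity $N$, and let $E=D(0,\sqrt N)$.
Then $E\cap V=\varnothing$ and
$\rho_\Lambda(z)=e^{-|z|^2}\sum_{j\ge N}|z|^{2j}/j!$. If $Y$ is a Poisson
variable of mean $N$, then
\[
 \frac1\pi\int_E\rho_\Lambda\,dA=\mathbb E(Y-N)_+\sim\sqrt{\frac N{2\pi}}.
\]
This is comparable to $\Per(E)$.
\end{example}

\section{Random configurations and zero modes}\label{sec:random}

\subsection{Stationary point processes}

The main step is conservation of area. It is a continuous counterpart of the
conservation of density for divisible sandpiles \cite{LMPU}.

\begin{proof}[Proof of Theorem C]
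The functions $w_\Lambda$ and $\rho_\Lambda$ are monotone limits of those of
finite configurations, so they are measurable. Both commute with translations;
for $\rho_\Lambda$ this follows from the unitary Weyl translations of $\F$. Put
$p=\mathbb P(0\in V(\Lambda))$. We show that $p=(1-\delta)_+$.

\emph{Step 1: $p\ge1-\delta$.}
Let $\Lambda_{z,R}$ be the restriction of $\Lambda$ to $D(z,R)$. If $|z|<M-R$,
then $\Omega(\Lambda_{z,R})\subset\Omega(\Lambda_{0,M})$. Stationarity and
Proposition~\ref{prop:cells}(ii) give
\[
 \pi(M-R)^2\,\mathbb P\bigl(0\in\Omega(\Lambda_{0,R})\bigr)
 \le\mathbb E\,|\Omega(\Lambda_{0,M})|=\pi\delta M^2.
\]
Let $M\to\infty$ and then $R\to\infty$. By Proposition~\ref{prop:cells}(i),
$1-p\le\delta$.

\emph{Step 2: if $p>0$, then $p=1-\delta$.}
By the ergodic theorem, almost surely
\[
 \one_{V(\Lambda)}(Rz)\,dA\to p\,dA,\qquad
 R^{-2}\sum_{\lambda\in\Lambda}\delta_{\lambda/R}\to\frac\delta\pi\,dA
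\]
vaguely as $R\to\infty$. In particular, $V(\Lambda)\ne\varnothing$. Put
$W_R(z)=R^{-2}w_\Lambda(Rz)$. By \eqref{eq:vacant},
$\Delta W_R\to2(1-p-\delta)$ in distributions.

On the other hand, $W_R\ge0$ and $\Delta W_R\le2$. So the mean of $W_R$ over a
disk of radius $t$ centered at one of its zeros is at most $t^2/4$. Fix a
compact set and $\varepsilon>0$. Since $p>0$, for large $R$ the set is covered
by $O(\varepsilon^{-2})$ disks of radius $\varepsilon$ centered at zeros of
$W_R$. The integral of $W_R$ over the set is then $O(\varepsilon^2)$. Hence
$W_R\to0$ in $L^1_{\rm loc}$, and $1-p-\delta=0$.

\emph{Step 3: conclusion.}
The two steps give $p=(1-\delta)_+$. Apply Theorem B(ii) to $E=D(0,R)$, take
expectations, divide by $\pi R^2$, and let $R\to\infty$. This gives
$\mathbb E\rho_\Lambda(0)=p$. If $\delta\ge1$, then $\int\rho_\Lambda\,dA=0$
almost surely, so $\I(\Lambda)=\{0\}$. If $\delta<1$, then $|V(\Lambda)|=\infty$
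almost surely, and Theorem A applies.
\end{proof}

\subsection{Zero modes of the Pauli operator}

Let $B$ be a bounded real magnetic field on the plane, and let $\psi$ be a $C^1$
solution of $\Delta\psi=B$. The zero modes of the Pauli operator with the two
spins are the square-integrable functions $ge^{-\psi}$ and $\overline ge^{\psi}$
with $g$ entire \cite{AC,RS}. Let $N_\pm$ be the dimensions of these two spaces.
Let $V_\pm$ be the set where $\pm\psi$ equals its largest subharmonic minorant;
it is empty if there is no minorant. These sets depend only on $B$. Thus $V_+$
is the region where positive flux remains after the negative flux has been swept
onto it.

\begin{corollary}[Aharonov--Casher formula for arbitrary bounded fields]
\label{cor:pauli}
Put $m_\pm=\frac1{2\pi}\int_{V_\pm}(\pm B)\,dA\in[0,\infty]$. Then
\[
 m_\pm-1\le N_\pm\le m_\pm+1.
\]
\end{corollary}

\begin{proof}
The statement is invariant under dilations, so we may assume that $|B|\le2$.
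Then both $\psi$ and $-\psi$ are weights. By Lemma~\ref{lem:envelope}, their
envelopes have Riesz masses $m_\pm$. Apply Theorem~\ref{thm:global}.
\end{proof}

Theorem~\ref{thm:local} gives the corresponding local density of zero modes. If
$B\ge0$, then $V_+=\C$ and $w=0$. For $0<m_+<\infty$,
Theorem~\ref{thm:global}(iii) then returns the classical value
$N_+=\lceil m_+\rceil-1$.

\section{Exact zero sets in the disk}\label{sec:disk}

For $\alpha>0$, put $\phi(z)=-\alpha\log(1-|z|^2)$, and let $A^{-\alpha}$ be the
space of holomorphic functions on the unit disk $\D$ with $|f|e^{-\phi}$
bounded. Replace $\C$ by $\D$ and $|z|^2/2$ by $\phi$ in \eqref{eq:obstacle}.
This defines a cell sum $\Omega_\alpha(Z)$ in which area is measured by
$\frac1{2\pi}\Delta\phi$, a multiple of hyperbolic area.

The Korenblum--Seip density conditions for zero sets of $A^{-\alpha}$ leave a
gap between necessity and sufficiency \cite[Chapter~4]{HKZ}. The next criterion
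has no gap. Its analytic step is Luecking's averaging argument \cite{Luecking},
and related dual criteria are due to Khabibullin \cite{Khabibullin}. Our
contribution here is the geometric form.

\begin{theorem}\label{thm:disk}
A locally finite multiset $Z\subset\D$ is the divisor of a function in
$A^{-\alpha}$ if and only if $\Omega_\alpha(Z-F)\ne\D$ for some finite $F\le Z$.
\end{theorem}

\begin{proof}
Suppose that $f$ has divisor $Z$ and $|f|\le e^\phi$. We find a finite $F$ and a
function $f_1$ with divisor $Z-F$ such that $|f_1|e^{-\phi}$ attains a maximum
$M$ in $\D$. If $Z$ satisfies the Blaschke condition, take $F=\varnothing$ and
let $f_1$ be the Blaschke product. Otherwise fix $z_1\notin Z$. Divide $f$ by a
finite Blaschke product with zeros $F\le Z$, chosen so that the quotient $f_1$
satisfies $|f_1(z_1)|e^{-\phi(z_1)}>1$. The upper limit of $|f_1|e^{-\phi}$ at
the boundary is at most one, so a maximum exists. In both cases the competitor
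$\log(|f_1|/M)$ touches $\phi$, and the point of contact is not in
$\Omega_\alpha(Z-F)$.

Conversely, suppose that $\Omega_\alpha(Z-F)\ne\D$. Then there is a subharmonic
$T\le\phi$ with Riesz measure $\nu=(Z-F)+\nu'$, where $\nu'\ge0$. Put
\[
 \varphi_a(z)=\frac{a-z}{1-\overline az},\qquad
 \eta(\zeta)=\log\frac1{|\zeta|}-\frac{1-|\zeta|^2}2\ge\frac{(1-|\zeta|^2)^2}4.
\]
Integrate Jensen's formula for $T\circ\varphi_z$ over the radius. Since
$|\varphi_z(a)|=|\varphi_a(z)|$, for almost every $z$ we obtain
\begin{equation}\label{eq:berezin}
 T(z)+\int\eta(\varphi_a(z))\,d\nu(a)=\frac1\pi\int_\D T\circ\varphi_z\,dA
 \le\frac1\pi\int_\D\phi\circ\varphi_z\,dA=\phi(z)+\alpha.
\end{equation}
In particular, $\int(1-|a|^2)^2d\nu(a)<\infty$. Hence the nonnegative functions
\[
 E(z)=\int\eta(\varphi_a(z))\,d\nu'(a),\qquad
 L(z)=\frac12\int|\varphi_a(z)-a|^2\,d\nu'(a)
\]
are locally integrable. For each $a$, the difference
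$|\varphi_a|^2-|\varphi_a-a|^2$ is harmonic. Therefore
$\Delta(E-L)=-2\pi\nu'$, and $T+E-L$ has Riesz measure $Z-F$. It equals
$\log|f|$ almost everywhere for a holomorphic $f$ with divisor $Z-F$. By
\eqref{eq:berezin}, $\log|f|\le T+E\le\phi+\alpha$. Multiplying $f$ by a
polynomial with zeros $F$ completes the proof.
\end{proof}

\end{document}
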